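\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbf G}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nrd}{\operatorname{Nrd}}

\title{Non commutative $L^p$ spaces of lattices over local fields without Grothendieck's approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lafforgue and de la Salle proved that, for $p\neq2$ and $r$ large, the non-commutative $L^p$ space of a lattice in $SL_r(F)$, $F$ a non-archimedean local field, lacks the operator space approximation property. We show that the obstruction is already present in the underlying Banach space. For every $p\neq2$ and all $r$ outside a set of density zero, the $L^p$ space of every lattice in $SL_r(F)$, over every local field, fails Grothendieck's approximation property, and even the compact approximation property. The same holds for all large $r$ if the lattice does not come from a division algebra of degree $r$. Cocompact lattices are included.
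\end{abstract}

\section*{Introduction}

A Banach space has the \emph{approximation property} (AP) if its identity is a limit of finite rank operators, uniformly on compact sets. Allowing compact operators, one gets the \emph{compact approximation property} (CAP). For an operator space, these are related to the completely bounded and the operator space approximation properties by
\[\mathrm{CBAP}\Longrightarrow\mathrm{OAP}\Longrightarrow\mathrm{AP}\Longrightarrow\mathrm{CAP}.\]
Here AP always refers to Banach spaces, never to the group property of Haagerup and Kraus. For a discrete group $\Gamma$ and $1\le p<\infty$, let $X_p(\Gamma)$ be the $L^p$ space of its von Neumann algebra. Let $X_\infty(\Gamma)=C^*_{\rm red}(\Gamma)$. Throughout,
\[\theta=|1/p-1/2|.\]

Lafforgue and de la Salle \cite{LS} proved that $X_p(\Gamma)$ fails the OAP when $\Gamma$ is a lattice in $SL_r(F)$, $F$ is non-archimedean, $r\ge2n+1$ and $\theta>1/(2n+2)$. They also treated $F=\R$ with $n=1$, and de Laat and de la Salle \cite{dLS} reached every $p\neq2$ over $\R$. For $r=3$ the range is optimal, by Lai and Liu \cite{LL}.

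Less is known about the AP. Huang and Xu \cite{HX}, extending \cite{JNRX}, obtained for each $1<p\neq2<\infty$ a non-commutative $L^p$ space without the AP, by an argument that does not identify the algebra. De Laat \cite{dL} proved that $C^*_{\rm red}(SL_3(\Z))$ fails the AP. This is the work closest to ours. His proof takes place in Heisenberg subgroups of the lattice, so it does not apply to cocompact lattices, and in particular to no lattice over a $p$-adic field.

In what follows $F$ is any local field, archimedean or not, and $1\le p\le\infty$. For $s\geq3$ put
\[\theta_F(s)=\frac1s\ \text{ if }\operatorname{char}F=0,\qquad \theta_F(s)=\frac1{2s-2}\ \text{ if }\operatorname{char}F>0.\]

\begin{thmA}\label{A}
Let $r=r_1r_2$ with $r_1,r_2\ge3$ coprime, and let $\Gamma$ be any lattice in $SL_r(F)$. If $\theta>\theta_F(\min(r_1,r_2))$, then $X_p(\Gamma)$ fails the CAP.
\end{thmA}

Almost every integer has two distinct prime factors above any given bound. So for each $p\ne2$, Theorem \ref{A} applies to all $r$ outside a set of density zero. A mild assumption on the lattice removes the condition on the factors of $r$.

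\begin{thmA}\label{B}
Let $r\ge5$, and let $\Gamma$ be a lattice in $SL_r(F)$ in which some element of infinite order has the eigenvalue $1$. Then $X_p(\Gamma)$ fails the CAP if $\theta>2/r$. More precisely, it suffices that $\theta>\theta_F(r-\max(e,2))$, where $e\le r/2$ is the degree of the division algebra attached to $\Gamma$ in section \ref{sec:arith}.
\end{thmA}

The assumption excludes exactly the lattices with $e=r$, and it holds for all non-cocompact lattices. In characteristic $0$, the usual cocompact lattices defined by hermitian forms over a field have $e=1$, and the condition is $\theta>1/(r-2)$. In positive characteristic, with $e=1$ and $r\ge8$, the range of $p$ is larger than in \cite{LS}. After taking a square, no assumption is needed.

\begin{thmA}\label{C}
Let $r\ge3$ and let $\Gamma$ be any lattice in $SL_r(F)$. If $\theta>\theta_F(r)$, then $X_p(\Gamma\times\Gamma)$ fails the CAP.
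\end{thmA}

One would like to have the conclusion for $\Gamma$ itself, for every lattice and in the whole range of \cite{LS}. We do not prove this. In particular, we do not decide the AP for $X_p(\Gamma)$ when $r=3,4$, or when $\Gamma$ comes from a division algebra of prime power degree $r$.

The three theorems are deduced from the following one.

\begin{thmA}\label{D}
Let $\Gamma$ be a discrete group with subgroups $\Lambda,\Lambda'$ isomorphic to lattices in $SL_s(F)$ and $SL_{s'}(F)$, where $3\le s\le s'$. Assume that $\Lambda$ commutes with a non-abelian free subgroup of $\Lambda'$, and that $\Lambda'$ commutes with a non-abelian free subgroup of $\Lambda$. If $\theta>\theta_F(s)$, then $X_p(\Gamma)$ fails the CAP.
\end{thmA}

Following Enflo \cite{E}, we look for a convergent sequence of averaged traces. As in \cite{dL}, they are given by probability measures on $\Gamma$. The words of length $O(n)$ in a free group commuting with $\Lambda$ can play the role of $n\times n$ matrix coefficients for $\Lambda$. The main point is that matrices of size $n$ suffice to append to a random element of $\Lambda$, at cost $n^{-\eps}$, a word much longer than $n$. We append words from the second free group. These supply larger matrices to $\Lambda'$, and the two subgroups take turns.

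The paper is organized as follows. Section \ref{sec:schur} constructs the incidence matrices that we need. Section \ref{sec:G} applies them to multipliers on $SL_s(F)$, and section \ref{sec:lattice} passes to lattices. Theorem \ref{D} and Theorem \ref{C} are proved at the end of section \ref{sec:discrete}. Theorems \ref{A} and \ref{B} are proved in section \ref{sec:arith}.

\section{Schur multipliers of bounded size}\label{sec:schur}

Until the end of section \ref{sec:lattice} we fix $F$, $s\ge3$ and $p$ with $\eps=\theta-\theta_F(s)>0$. The letter $C$ denotes constants depending only on these data and, later, on a fixed lattice. The absolute value of $F$ is the usual modulus on $\R$ or $\C$, and the normalized one otherwise. Vectors carry the euclidean norm in the first case and the supremum norm in the second. Matrices over $F$ carry the operator norm.

\subsection{Notation}
For $m\in M_n(\C)$, let $\|m\|_{MS^p}$ be the norm of $A\mapsto(m_{ij}A_{ij})$ on the Schatten class $S^p_n$. It is the same for $p$ and for the conjugate exponent $p'$, and
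\[\max|m_{ij}|\le\|m\|_{MS^p}\le n\max|m_{ij}|.\]
For a bounded function $\psi$ on a group, set
\[\|\psi\|_{(n)}=\sup\big\|(\psi(x_iy_j))_{i,j\le n}\big\|_{MS^p},\]
the supremum being over all $x_1,\dots,x_n,y_1,\dots,y_n$ in the group. This norm dominates $\|\psi\|_\infty$, is non-decreasing in $n$, and is invariant under translations and inversion. For a summable function $\mu$ on a discrete group, set
\[\|\mu\|_{(n)}^*=\sup\{|\langle\mu,\psi\rangle|:\|\psi\|_{(n)}\le1\}.\]

\subsection{Incidence matrices}
The next lemma is a variant of the estimates for point-hyperplane incidences in \cite{Laf,LS}. The additional feature is the gap in (ii), which can be made arbitrarily large while the size of the matrix stays fixed.

\begin{lemma}\label{incidence}
Let $d=s-2$ and $Q\ge n\ge C$. There are $n'\le n$, a set $I\subset\{1,\dots,n'\}^2$, vectors $v_i,u_j\in F^d$ and scalars $b_i,c_j\in F$ ($i,j\le n'$) such that, with $w_{ij}=v_i\cdot u_j+b_i+c_j$,
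\begin{enumerate}
\item[(i)] $\|v_i\|\le1/Q$ and $\|u_j\|\le Q^{C\log n}$;
\item[(ii)] $|w_{ij}|\le1/Q$ on $I$, and $|w_{ij}|\ge Q$ outside $I$;
\item[(iii)] $\|1_I\|_{MS^p}\ge n^\eps/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_F\ge1$ be such that every interval $[t,c_Ft]$, $t>0$, meets $|F|$. It suffices to obtain (iii) together with $\|v_i\|,\|u_j\|\le n$ and
\begin{equation}\label{gap}
|w_{ij}|\le\frac{\eta}{c_FQ^2}\ \text{ on }I,\qquad|w_{ij}|\ge\eta\ \text{ outside }I,
\end{equation}
for some $\eta\ge Q^{-C\log n}$. Indeed, choose $\alpha,\beta\in F$ with $1/c_F\le nQ|\alpha|\le1$ and $Q\le\eta|\beta|\le c_FQ$, and replace $v,u,b,c$ by $\alpha v,\alpha^{-1}\beta u,\beta b,\beta c$.

Let $1/q=1/2+\theta$, so that $q\in\{p,p'\}$. Let $\mathcal R$ be a finite commutative ring and $B\subset\mathcal R$. Let $m$ be the matrix with rows $(v,b)$ and columns $(u,c)$ in $B^d\times\mathcal R$, equal to $1$ if $v\cdot u+b+c=0$ and to $0$ otherwise. By Fourier transform in $b$ and $c$, it has the singular values of $\bigoplus_\chi A_\chi^{\otimes d}$. Here $\chi$ runs over the additive characters of $\mathcal R$ and $A_\chi=(\chi(vu))_{v,u\in B}$. Testing on the matrix with all entries $1$ gives
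\begin{equation}\label{test}
\|m\|_{MS^p}\ge\frac1{|B|^d|\mathcal R|}\Big(\sum_\chi\|A_\chi\|_q^{dq}\Big)^{1/q}.
\end{equation}

\emph{Characteristic $0$.} Take $M=\lfloor(n/d)^{1/s}\rfloor$, $P=dM^2$, $\mathcal R=\Z/P\Z$ and $B=\{1,\dots,M\}$. Then $n'=dM^s\le n$. The average of $\|A_\chi\|_4^4$ is the number of solutions in $B$ of $(v-v')(u-u')\equiv0\bmod P$. Since $P\ge M^2$, this is at most $2M^3$. So $\|A_\chi\|_4^4\le4M^3$ for at least half of the $\chi$. As $\|A_\chi\|_2^2=M^2$, Jensen's inequality gives, for these $\chi$,
\[\|A_\chi\|_q^q\ge M^2(4M)^{q/2-1},\qquad\text{hence}\qquad\|A_\chi\|_q\ge M^{1+\theta}/2.\]
By \eqref{test}, $\|m\|_{MS^p}\ge M^{s\theta-1}/C\ge n^\eps/C$. Represent $b,c$ by integers in $[1,P]$. The congruence defining $m$ splits into the three integer equations $v\cdot u+b+c=kP$, $k=1,2,3$. The solution set $I$ of one of them satisfies (iii). Replace $c$ by $c-kP$. Then $w_{ij}=0$ on $I$, and elsewhere $w_{ij}$ is a non-zero integer in $[-3n,3n]$. So \eqref{gap} holds with $\eta=(3n)^{-C}$.

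\emph{Characteristic $\ell>0$.} Take $B=\mathcal R=\mathbb F_\ell[X]/(X^k)$, with $k$ maximal such that $n'=|\mathcal R|^{d+1}\le n$. At least half of the $\chi$ are non-trivial on $X^{k-1}\mathcal R$, and for these $|\mathcal R|^{-1/2}A_\chi$ is unitary. By \eqref{test},
\[\|m\|_{MS^p}\ge\tfrac12\,n'^{\,\theta-1/(2d+2)}\ge n^\eps/C.\]
Let $I$ be the support of $m$. Lift the elements of $\mathcal R$ to polynomials, and evaluate them at some $\zeta\in F$ with $1/c_F\le c_FQ^2|\zeta|\le1$. Then $|w_{ij}|\le|\zeta|^k$ on $I$ and $|w_{ij}|\ge|\zeta|^{k-1}$ elsewhere. This is \eqref{gap} with $\eta=|\zeta|^{k-1}$.
\end{proof}

\section{Multipliers on $SL_s(F)$}\label{sec:G}

Let $G=SL_s(F)$, with elementary matrices $E_{kl}(t)=1+te_{kl}$. Fix $a=\operatorname{diag}(a_1,\dots,a_s)\in G$ with $|a_k/a_{k+1}|\ge2$ for all $k$. If $y$ is lower unitriangular, then
\begin{equation}\label{contract}
\|a^Nya^{-N}-1\|\le C2^{-N}\|y-1\|.
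\end{equation}
Call $\Theta:G\to\C$ \emph{$L$-Lipschitz} if, for all $g,x,x'\in G$,
\[|\Theta(xgx')-\Theta(g)|\le L(\|x-1\|+\|x'-1\|).\]
We use the Heisenberg subgroups of $G$, an idea found in different forms in \cite{Laf,LS,Op}.

\begin{lemma}\label{move}
Let $L\ge n\ge C$ and $N\ge C\log n\log L$. Let $\Theta$ be $L$-Lipschitz with $\|\Theta\|_{(n)}\le2$. Then, for $1\le k<s$ and $|t|\le L$,
\[|\Theta(a^NE_{k,k+1}(t))-\Theta(a^N)|\le Cn^{-\eps}.\]
\end{lemma}

\begin{proof}
Write $Z=E_{k,k+1}$. Index the coordinates of $F^{s-2}$ by $l\notin\{k,k+1\}$, and put
\begin{align*}
U(v)&=\prod_{l<k}E_{l,k+1}(v_l)\prod_{l>k+1}E_{kl}(v_l),\\
V(u)&=\prod_{l<k}E_{kl}(-u_l)\prod_{l>k+1}E_{l,k+1}(u_l).
\end{align*}
These matrices commute with $Z(t)$, the matrix $V(u)$ is lower unitriangular, and
\[U(v)V(u)=V(u)Z(v\cdot u)U(v).\]
Apply Lemma \ref{incidence} with $Q=L^4$. Set $x_i=a^NU(v_i)Z(b_i)$ and $y_j=V(u_j)Z(c_j)$. Then
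\[x_iZ(t)y_j=\big(a^NV(u_j)a^{-N}\big)\,a^NZ(w_{ij}+t)\,U(v_i).\]
By (i), \eqref{contract} and the assumption on $N$, the two outer factors are within $C/Q$ of $1$. Hence
\[\Theta(x_iZ(t)y_j)=\Theta(a^NZ(w_{ij}+t))+O(L/Q).\]
If $(i,j)\in I$, this is $\Theta(a^NZ(t))+O(L/Q)$.

If $(i,j)\notin I$, let $D$ be the diagonal matrix with entry $1+t/w_{ij}$ in position $k$, the inverse of this number in one position outside $\{k,k+1\}$, and $1$ elsewhere. Then $\|D^{\pm1}-1\|\le2L/Q$ and
\[a^NZ(w_{ij}+t)=D\,a^NZ(w_{ij})\,D^{-1}.\]
In both cases, therefore,
\[\Theta(x_iZ(t)y_j)-\Theta(x_iy_j)=\big(\Theta(a^NZ(t))-\Theta(a^N)\big)1_I(i,j)+O(L^{-2}).\]
The left side has $MS^p$ norm at most $4$, and the error term has $MS^p$ norm at most $CnL^{-2}\le C$. We conclude by (iii).
\end{proof}

\section{From the whole group to a lattice}\label{sec:lattice}

Let $\Lambda$ be a lattice in $G$, and let $\Omega$ be a Borel fundamental domain for $G/\Lambda$, of Haar measure $1$. Define $\gamma:G\to\Lambda$ by $g\in\Omega\gamma(g)$. Then $\gamma(gh)=\gamma(g)h$ for $h\in\Lambda$. We identify measures with their densities, and write $x\rho$ and $\rho x$ for the translates of a measure $\rho$.

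For $0<\delta\le1$, let $\sigma_\delta$ be the probability density on $G$ proportional to $\max(0,\delta-\|g-1\|)$. It is supported in a fixed compact set and bounded by $C\delta^{-C}$. In both the uniform norm and the $L^1$ norm,
\begin{equation}\label{bump}
\|x\sigma_\delta-\sigma_\delta\|+\|\sigma_\delta x-\sigma_\delta\|\le C\delta^{-C}\|x-1\|\qquad(x\in G).
\end{equation}
Let $m_N$ be the law of $\gamma(xa^Nx')$, where $x,x'$ are independent with law $\sigma_1$. The aim of this section is the following statement, in which $R$ may be far larger than $n$.

\begin{prop}\label{append}
Let $R\ge n\ge C$ and $N\ge C\log n\log R$. If $k\ge0$ and $h\in\Lambda$ satisfy $\|a^k\|\le R$ and $\|h\|\le R$, then
\[\|m_{N+k}h-m_N\|_{(n)}^*\le Cn^{-\eps}.\]
\end{prop}

We will use it in this form.

\begin{corollary}\label{cor}
Let $\mu_j=m_{4^j}$ and $A>1$. For all large $j$ and all $h,h'\in\Lambda$ of norm at most $A^{2^j}$,
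\[\|\mu_{j+1}h'-\mu_jh\|_{(2^j)}^*\le Cj2^{-\eps j}.\]
\end{corollary}

\begin{proof}
Take $n=2^j$ and $\log R=4^j/(Cj)$. For large $j$ we have $R\ge\max(n,A^{2^j})$, and the proposition applies to every $N\ge4^j$. Two applications remove $h$ and $h'$. Then $O(j)$ applications lead from $N=4^j$ to $N=4^{j+1}$.
\end{proof}

\subsection{A mixing estimate}
Let $\pi$ be the representation of $G$ on $L^2(G/\Lambda)$. Let $\beta_T$ be the law of $E_{s1}(b)$, for $b$ uniform in $\{|b|\le T\}$. The next lemma is classical. We recall the argument, which follows \cite[Chapter V]{HT}, in order to cover all local fields at once.

\begin{lemma}\label{mixing}
Let $\xi\in L^2(G/\Lambda)$ have mean $0$, with $\|\xi\|\le L$ and $\|\pi(g)\xi-\xi\|\le L\|g-1\|$ for all $g$. Then $\|\pi(\beta_T)\xi\|\le CLT^{-1/8}$.
\end{lemma}

\begin{proof}
The copy of $SL_2(F)$ in the coordinates $1,s$ normalizes the subgroup $E_{12}(F)E_{s2}(F)\simeq F^2$. By the Howe--Moore theorem \cite{HM}, this subgroup fixes no non-zero vector of mean $0$. On these vectors its spectral measure $P$ therefore lives on $F^2\setminus\{0\}$. With a suitable identification of the dual, $\pi(g)P(B)\pi(g)^{-1}=P(gB)$ for $g\in SL_2(F)$.

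Let $z\in F$ with $M=|z|\ge1$, and set
\[B_1=\{(x,y):|y|\le|x|/M\},\qquad B_2=\{(x,y):|x|\le|y|/M\}.\]
There are at least $M^{1/2}/C$ elements $t$ with $|t|\le M^{-1/2}$ and mutual distances greater than $2/M$. The shears $g_t(x,y)=(x,y+tx)$ send $B_1\setminus\{0\}$ to disjoint sets. For one of these $t$ we get
\[\|P(B_1)\xi\|=\|P(g_tB_1)\pi(g_t)\xi\|\le\|P(g_tB_1)\xi\|+LM^{-1/2}\le CLM^{-1/4}.\]
The same bound holds for $B_2$. Now $g=\operatorname{diag}(z,z^{-1})$ maps the complement of $B_2$ into $B_1$. So $|\langle\pi(g)\xi_1,\xi_2\rangle|\le CL^2M^{-1/4}$ whenever $\xi_1,\xi_2$ satisfy the assumptions of the lemma. These assumptions are preserved by the standard maximal compact subgroup. The Cartan decomposition then gives
\[|\langle\pi(E_{s1}(b))\xi,\xi\rangle|\le CL^2|b|^{-1/4}.\]
Integrating, $\|\pi(\beta_T)\xi\|^2\le CL^2T^{-1/4}$.
\end{proof}

\subsection{Induction of multipliers}
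Fix $\psi:\Lambda\to\C$ with $\|\psi\|_{(n)}\le1$. We induce it to $G$ in the manner of Haagerup \cite{H}. For $g\in G$ and a probability measure $\rho$ on $G$, put
\[\Phi(g)=\int\psi(\gamma(xg))\,\sigma_1(x)\,dx,\qquad S(\rho)=\int\Phi(a^Ny)\,d\rho(y).\]
We have $|\Phi|\le1$ and, by \eqref{bump},
\begin{equation}\label{left}
|\Phi(xg)-\Phi(g)|\le C\|x-1\|.
\end{equation}

\begin{lemma}\label{step}
Let $R\ge n\ge C$, $N\ge C\log n\log R$, and $\rho=y\sigma_{1/R}$ with $\|y\|\le R$. If $|k-l|=1$ and $|t|\le R$, then
\[|S(E_{kl}(t)\rho)-S(\rho)|\le Cn^{-\eps}.\]
\end{lemma}

\begin{proof}
For $l=k-1$ this follows from \eqref{contract} and \eqref{left}. Let $l=k+1$ and $Z=E_{k,k+1}$.

For a density $f$ on $G$, write $\bar f(g\Lambda)=\sum_{h\in\Lambda}f(gh)$. A fixed compact set meets each coset $g\Lambda$ in boundedly many points. Also $\|y^{-1}gy-1\|\le R^s\|g-1\|$. So, by \eqref{bump}, $\xi=\bar\rho-1$ satisfies the assumptions of Lemma \ref{mixing} with $L=R^C$. We can thus choose $T\le R^C$ such that $\kappa=\beta_T*\rho$ satisfies
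\begin{equation}\label{flat}
\|\bar\kappa-1\|_2\le1/n.
\end{equation}
Define $\Theta(g)=\int\Phi(gz)\kappa(z)\,dz$. We check three properties.

\emph{(a) $\Theta$ is $R^C$-Lipschitz.} On the left this is \eqref{left}. On the right, $|\Theta(gx)-\Theta(g)|\le\|x\kappa-\kappa\|_1$. The measure $\kappa$ is an average of measures $z\sigma_{1/R}$ with $\|z\|\le R^C$, and we apply \eqref{bump} to $z^{-1}xz$.

\emph{(b) $\|\Theta\|_{(n)}\le2$.} The function $\Theta$ is an average of left translates of $\Theta_0(g)=\int\psi(\gamma(gz))\kappa(z)\,dz$. For $x_i,y_j\in G$,
\[\Theta_0(x_iy_j)=\int_\Omega\sum_{h\in\Lambda}\psi(\gamma(x_i\omega)h)\,\kappa(y_j^{-1}\omega h)\,d\omega.\]
Fix $\omega$ and let $f_j(\omega)=\bar\kappa(y_j^{-1}\omega\Lambda)$. The integrand is $f_j(\omega)\,\mathbb E\,\psi(\gamma(x_i\omega)h_j)$, for random elements $h_j\in\Lambda$ that do not depend on $i$. Its $MS^p$ norm is therefore at most
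\[\max_jf_j(\omega)\le1+\sum_j|f_j(\omega)-1|.\]
By \eqref{flat}, the integral of this function is at most $2$.

\emph{(c) $\Theta(a^NZ(t))=S(Z(t)\rho)+O(1/n)$ for $|t|\le R$.} Let $|b|\le T$. Since $s\ge3$, the matrix $Z(t)E_{s1}(b)Z(-t)$ is lower unitriangular. Its norm is at most $R^C$. By \eqref{contract} and \eqref{left}, for every $z\in G$,
\[|\Phi(a^NZ(t)E_{s1}(b)z)-\Phi(a^NZ(t)z)|\le2^{-N}R^C\le1/n.\]

By (a) and (b), Lemma \ref{move} applies to $\Theta$ with $L=R^C$. By (c), its conclusion is the desired inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{append}]
Every $g\in G$ with $\|g\|\le R^3$ is a product of at most $C$ matrices $E_{l,l\pm1}(t)$ with $|t|\le R^C$. This is Gaussian elimination with a pivot of maximal modulus in each column: the pivots are at most $CR^3$ and their product has modulus $1$, so each is at least $R^{-C}$.

Choose a constant $C_1\ge s+1$ such that $R_1=R^{C_1}$ bounds these $|t|$ and the norms of all partial products. Let $\delta=1/R_1$. Applying Lemma \ref{step}, with $R_1$ in place of $R$, to each factor, we get
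\begin{equation}\label{translate}
|S(g\sigma_\delta)-S(\sigma_\delta)|\le Cn^{-\eps}\qquad(\|g\|\le R^3).
\end{equation}

By the definition of $m_N$, we have $\langle m_{N+k}h,\psi\rangle=S(\rho)$ with $\rho=a^k\sigma_1h$. The measure $\rho$ is supported in $\{\|g\|\le R^3\}$. By \eqref{bump},
\[\|\rho*\sigma_\delta-\rho\|_1\le\sup_{\|z-1\|\le\delta}\|\sigma_1hzh^{-1}-\sigma_1\|_1\le CR^s\delta\le C/n.\]
Averaging \eqref{translate} with respect to $\rho$ therefore gives
\[\langle m_{N+k}h,\psi\rangle=S(\sigma_\delta)+O(n^{-\eps}).\]
It remains to subtract the same formula for $k=0$ and $h=1$.
\end{proof}

\section{Discrete groups with commuting subgroups}\label{sec:discrete}

Let $\Gamma$ be a discrete group, with regular representation $\lambda$ and canonical trace $\tau$. Let $X=X_p(\Gamma)$. For $y$ in the group algebra, let $y^\sharp\in X^*$ be the functional $x\mapsto\tau(xy^*)$. Its norm is at most $\|y\|_{p'}$.

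\subsection{Diagonal tensors}
As in \cite{dL}, we attach to $\mu\in\ell^1(\Gamma)$ the element
\[\Delta(\mu)=\sum_g\mu(g)\,\lambda(g)^\sharp\otimes\lambda(g)\]
of the projective tensor product $X^*\widehat\otimes X$, and denote its norm by $\|\mu\|_\Delta$. This norm is invariant under translations. So it does not increase under convolution by a probability measure on either side. The following is a form of Enflo's criterion.

\begin{lemma}\label{enflo}
Suppose that probability measures $\rho_j$ on $\Gamma$ tend to $0$ pointwise and satisfy $\sum_j\|\rho_{j+1}-\rho_j\|_\Delta<\infty$. Then $X$ fails the CAP.
\end{lemma}

\begin{proof}
Write $\lim_j\Delta(\rho_j)=\sum_i\xi_i\otimes x_i$, with $\sum\|\xi_i\|<\infty$ and $x_i\to0$. For $T\in B(X)$, let
\[\beta(T)=\sum_i\xi_i(Tx_i)=\lim_j\sum_g\rho_j(g)\,\lambda(g)^\sharp(T\lambda(g)).\]
Then $\beta$ is continuous for uniform convergence on compact sets, and $\beta(\mathrm{id})=1$. As $g\to\infty$, the functionals $\lambda(g)^\sharp$ tend to $0$ pointwise, hence uniformly on compact sets. So $\beta(T)=0$ when $T$ is compact.
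\end{proof}

\subsection{Free groups as matrix coefficients}
We need Voiculescu's inequality \cite{V}: if the $y_i$ are freely independent and of trace $0$, then
\[\Big\|\sum y_i\Big\|\le\max\|y_i\|+2\Big(\sum\|y_i\|_2^2\Big)^{1/2}.\]
The averaging over row and column signs in the next proof goes back to Szankowski \cite{Sz}.

\begin{lemma}\label{free}
Let $\Lambda$ and $H$ be commuting subgroups of $\Gamma$, with $H$ free on two generators $u,v$. For each $n$ there is a probability measure $\nu\le n^{-2}$ on the words of length at most $9n$ in $H$ such that
\[\|\mu*\nu\|_\Delta\le6\|\mu\|_{(n)}^*\qquad(\mu\in\ell^1(\Lambda)).\]
\end{lemma}

\begin{proof}
The elements $u$ and $w_i=v^iuv^{-i}$, $1\le i\le2n$, are free. Let $c_l=1-|l|/n$ for $|l|<n$, and $c=\sum c_l^2$. Then $2n/3\le c\le n$. Let $\nu$ be the law of $w_iu^lw_{n+j}$, where $i,j,l$ are independent, $i$ and $j$ are uniform in $\{1,\dots,n\}$, and $l$ has weights $c_l^2/c$.

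Fix $x_1,\dots,x_n,y_1,\dots,y_n\in\Lambda$. Choose independently and uniformly signs $\epsilon_i,\epsilon'_j$, a point $\zeta$ of the unit circle, and permutations $\alpha,\alpha'$ of $\{1,\dots,n\}$. Put
\begin{gather*}
U_i=\epsilon_i\lambda(x_iw_{\alpha(i)}),\qquad V_j=\epsilon'_j\lambda(w_{n+\alpha'(j)}y_j),\qquad z=\sum_lc_l\zeta^l\lambda(u^l),\\
J(A)=\sum_{i,j}A_{ij}U_izV_j\qquad(A\in M_n(\C)).
\end{gather*}
The element $z$ is a Fej\'er kernel: $z\ge0$, $\tau(z)=1$, $\|z\|=n$ and $\|z\|_2^2=c$. Since $H$ has trivial center, $\Lambda H\simeq\Lambda\times H$. Projecting to $H$, we see that $u$ and the group elements defining the $U_i$ and $V_j$ are free.

The $U_i(z-1)U_i^*$ are thus freely independent, and Voiculescu's inequality gives $\|\sum U_izU_i^*\|\le4n$. Similarly $\|\sum V_j^*zV_j\|\le4n$. Write $J(A)$ as the product of the row $(U_iz^{1/2})$, the matrix $A\otimes1$ and the column $(z^{1/2}V_j)$. We get $\|J(A)\|\le4n\|A\|$.

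Each of the families $(U_iz^{1/2})$ and $(z^{1/2}V_j)$ is orthonormal in $L^2$. So $\|J(A)\|_1\le\|A\|_1$ for $A$ of rank one, and hence for all $A$. By interpolation,
\begin{equation}\label{interp}
\|J(A)\|_p\,\|J(A')\|_{p'}\le4n\,\|A\|_p\,\|A'\|_{p'}.
\end{equation}

Averaging over the signs and over $\z\!$eta, and then over the permutations, gives
\[\mathbb E\big[J(A')^\sharp\otimes J(A)\big]=c\sum_{i,j}A_{ij}\overline{A'_{ij}}\,\Delta(\delta_{x_iy_j}*\nu).\]
Let $\mathcal B$ be a linear form of norm $1$ on $X^*\widehat\otimes X$, and set $\psi(x)=\mathcal B(\Delta(\delta_x*\nu))$ for $x\in\Lambda$. By \eqref{interp},
\[\Big|\sum_{i,j}\psi(x_iy_j)A_{ij}\overline{A'_{ij}}\Big|\le6\|A\|_p\|A'\|_{p'}.\]
Thus $\|\psi\|_{(n)}\le6$. Since $\mathcal B(\Delta(\mu*\nu))=\langle\mu,\psi\rangle$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $H\subset\Lambda'$ commute with $\Lambda$, and let $H'\subset\Lambda$ commute with $\Lambda'$, both free of rank two. Let $\nu_j$ on $H$ and $\nu_j'$ on $H'$ be given by Lemma \ref{free} with $n=2^j$. Their supports consist of words of length at most $9\cdot2^j$. Viewed in the lattices $\Lambda'$ and $\Lambda$, these words and their inverses have norm at most $A^{2^j}$, for a constant $A$.

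Let $\eps=\theta-\theta_F(s)$, and note that $\theta_F(s')\le\theta_F(s)$. Let $\mu_j$ be the measures of Corollary \ref{cor} on $\Lambda$. Let $\mu_j'$ be the images under inversion of the corresponding measures on $\Lambda'$. Put
\[d_j=\mu_{j+1}*\nu'_{j+1}-\mu_j*\nu'_j\in\ell^1(\Lambda),\qquad d'_j=\nu_{j+1}*\mu'_{j+1}-\nu_j*\mu'_j\in\ell^1(\Lambda').\]
By the corollary and convexity, $\|d_j\|^*_{(2^j)}$ and $\|d_j'\|^*_{(2^j)}$ are $O(j2^{-\eps j})$.

Consider the probability measures
\[\rho_j=\mu_j*\nu'_j*\nu_j*\mu'_j.\]
They are bounded by $4^{-j}$ pointwise, and
\[\rho_{j+1}-\rho_j=d_j*\nu_j*\mu'_j+\mu_{j+1}*\nu'_{j+1}*d'_j.\]
Since $\nu'_{j+1}$ commutes with $d'_j$, Lemma \ref{free} applies to both terms:
\[\|\rho_{j+1}-\rho_j\|_\Delta\le6\|d_j\|^*_{(2^j)}+6\|d_j'\|^*_{(2^{j+1})}=O(j2^{-\eps j}).\]
Lemma \ref{enflo} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
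A lattice in $SL_t(F)$, $t\ge2$, is linear and non-amenable. By the Tits alternative it contains a non-abelian free group. So Theorem \ref{D} applies to the two factors of $\Gamma\times\Gamma$.
\end{proof}

\section{Case of lattices in $SL_r(F)$}\label{sec:arith}

Let $\Gamma$ be a lattice in $SL_r(F)$, with $r\ge3$. We use the arithmeticity theorem of Margulis and Venkataramana (\cite[Chapter IX]{M}, \cite{Ve}). It provides a global field $k$, a place $v$ with $k_v\simeq F$, and a $k$-group $\GG$ isomorphic to $SL_r$ over $k_v$, with two properties. First, $\GG$ is compact at all places in the set $\Sigma$ of archimedean places other than $v$. Second, $\Gamma$ is commensurable with the group of points of $\GG(k)$ that are integral at all finite places other than $v$.

By the classification of forms of $SL_r$ \cite[\S26]{KMRT}, there is a division algebra $D$ of degree $e$, with $r=me$, such that one of the following holds:
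\begin{itemize}
\item $D$ has center $k$ and $\GG=SL_m(D)$;
\item the center of $D$ is a separable quadratic extension $k'$ of $k$, $D$ has an involution $\iota$ of the second kind, and $\GG$ is the special unitary group of a diagonal hermitian form on $D^m$.
\end{itemize}
The algebra $D$, and the extension $k'$ in the second case, split at $v$. Up to an automorphism of $SL_r$, the inclusion $\GG(k)\subset SL_r(F)$ comes from a splitting $M_m(D)\to M_r(F)$. If $m=1$, then $\GG$ is anisotropic and $\Gamma$ is cocompact.

Let $\GG'\subset\GG$ be a $k$-subgroup isomorphic over $k_v$ to $SL_t$, $t\ge2$. It is compact at $\Sigma$. So $\Gamma\cap\GG'(k_v)$ is a lattice in $SL_t(F)$, by the theorem of Borel, Harish-Chandra, Behr and Harder \cite[I.3.2]{M}. In particular it contains a non-abelian free group.

\begin{proof}[Proof of Theorem \ref{B}]
Let $g\in\Gamma$ have infinite order and the eigenvalue $1$. Some power $g^j$, $j\geq1$, lies in $\GG(k)$. Then $g^j-1$ is a non-zero and non-invertible element of $M_m(D)$, so $m\ge2$. This is all we use.

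For $J\subset\{1,\dots,m\}$, let $\GG_J$ be the subgroup of $\GG$ that preserves $D^J$ and fixes the other basis vectors. Over $k_v$ it is $SL_{e|J|}$. Put $\Gamma_J=\Gamma\cap\GG_J(k_v)$. Choose disjoint sets $J,J'$, with one element each if $e\ge2$, and with two elements each if $e=1$.

The groups $\Lambda=\Gamma_{J^c}$ and $\Lambda'=\Gamma_{J'^c}$ are lattices in $SL_s(F)$, where $s=r-\max(e,2)\ge r/2$. Thus $s\ge3$ and $\theta_F(s)\le2/r$. Moreover, $\Lambda$ commutes with $\Gamma_J\subset\Lambda'$, and $\Lambda'$ commutes with $\Gamma_{J'}\subset\Lambda$. Both $\Gamma_J$ and $\Gamma_{J'}$ contain non-abelian free groups, so Theorem \ref{D} applies.
\end{proof}

The elements of $\Gamma_J$ have the eigenvalue $1$. So the assumption of Theorem \ref{B} is equivalent to $m\ge2$, as stated in the introduction. For $m=1$ we need a decomposition of the algebra.

\begin{lemma}\label{split}
Suppose that $m=1$ and $r=r_1r_2$, with $r_1,r_2$ coprime. Then $\GG$ contains two commuting $k$-subgroups that are isomorphic over $k_v$ to $SL_{r_1}$ and $SL_{r_2}$.
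\end{lemma}

\begin{proof}
The primary decomposition gives $D=D_1\otimes D_2$, with $D_i$ of degree $r_i$ and split at $v$. In the first case, take the groups $SL_1(D_i)$.

In the second case we may assume that $\GG=SU(D,\iota)$ and that $r_2$ is odd. It suffices to show that $\iota$ is conjugate to a tensor product of involutions. By Albert's theorem \cite[Theorem 3.1]{KMRT}, an involution of the second kind exists exactly when the corestriction to $k$ is trivial. This condition passes to primary components, so $D_i$ has such an involution $\iota_i$. By weak approximation we may take $\iota_i$ definite at $\Sigma$.

Let $\iota_0=\iota_1\otimes\iota_2$. Then $\iota=\operatorname{Int}(u)\circ\iota_0$ for an $\iota_0$-symmetric element $u$, which is definite at $\Sigma$. Multiplying it by an element of $k^\times$, we may assume that it is positive there.

We claim that there is an $\iota_1$-symmetric $u_1\in D_1$, positive at $\Sigma$, with $\Nrd(u_1)\equiv\Nrd(u)$ modulo norms from $k'$. Let $S$ be the set of places where $\Nrd(u)$ is not a local norm from $k'$. It is finite of even cardinality, and consists of finite places that do not split in $k'$. If $S$ is empty, take $u_1=1$.

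Otherwise, note that at a place $w\in S$ the algebra $D_1$ splits, by Albert's theorem, and $\iota_1$ is adjoint to a diagonal form. Approximate at each such $w$ a diagonal matrix with distinct entries in $k_w$. This gives a symmetric $x\in D_1$ such that $k(x)$ has degree $r_1$ and is totally split at $S$. By class field theory, some $u_1\in k(x)^\times$ fails to be a local norm from $k'(x)$ at exactly one place above each $w\in S$, and nowhere else. It is positive at $\Sigma$. Its reduced norm is $N_{k(x)/k}(u_1)$, which fails to be a local norm exactly at $S$. The claim follows from Hasse's norm theorem.

As $r_2$ is odd, $u$ and $u_1\otimes1$ have the same reduced norm modulo norms from $k'$. So there is $c\in k'^\times$ for which the equations
\[u=y\,(u_1\otimes1)\,\iota_0(y),\qquad\Nrd(y)=c\]
define a torsor under a special unitary group. It has points at $\Sigma$, by positivity. It has points at $v$, where the group is $SL_r$. By the theorem of Kneser and Harder (\cite[Theorem 6.6]{PR}, \cite{Ha}), a torsor under a simply connected semisimple group over a global field has a rational point as soon as it has points at all archimedean places. For such a point $y$, the map $\operatorname{Int}(y)$ conjugates $(\operatorname{Int}(u_1)\circ\iota_1)\otimes\iota_2$ to $\iota$.
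\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $m\ge2$, apply Theorem \ref{B}, since $r-\max(e,2)\ge r/2\ge\min(r_1,r_2)$. If $m=1$, Lemma \ref{split} gives commuting subgroups of $\Gamma$ that are lattices in $SL_{r_1}(F)$ and $SL_{r_2}(F)$, and Theorem \ref{D} applies.
\end{proof}

\end{document}
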